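\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\title{The Bourgain--Lindenstrauss covering bound is not sharp}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
How many balls of diameter one are needed to cover a set of diameter one
in $\R^n$? Bourgain and Lindenstrauss showed in 1991 that
$(\sqrt{3/2}+o(1))^n$ are enough, where $\sqrt{3/2}=1.2247\ldots$.
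We prove that this base can be lowered: $1.2242^n$ balls are enough for
large $n$. A set that is hard to cover contains two clusters with distant
centroids. For large circumradius their mean squared distance is already
too great. For small circumradius a moment estimate, applied to both
endpoints of a pair at once, finds two points that are too far apart.
The same bound holds for piercing pairwise intersecting balls.
\end{abstract}
\maketitle

\section{Introduction}
How many balls of diameter one are needed to cover a set of diameter one
in $\R^n$? The question is due to Gr\"unbaum \cite{Grunbaum}. It is a
variant of Borsuk's problem in which the shape of the parts is prescribed.
By Jung's theorem the set lies in a ball of radius $1/\sqrt2$, and covering
all of that ball takes $(\sqrt2+o(1))^n$ balls.

Let $g_n$ be the smallest number of balls that is enough for every such set.
Danzer \cite{Danzer} showed in 1965 that $g_n$ grows exponentially.
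In 1991, Bourgain and Lindenstrauss \cite{BL} proved that
$1.0645^n\le g_n\le(\sqrt{3/2}+o(1))^n$ for large $n$. Arman, Bondarenko
and Prymak \cite{ABP} raised the lower base to $2/\sqrt3$. In July 2026,
together with Radchenko, they raised it above $1.1602$
\cite[Theorem~1]{Sym}.

The upper base $\sqrt{3/2}=1.2247\ldots$ has stood since 1991. Bikeev and
Raigorodskii \cite{BR} extended it to balls of diameter $b\le1$, obtaining
the bound $(b^{-2}+\frac12+o(1))^{n/2}$. In November 2026, Bikeev, Voronov
and Raigorodskii \cite{BVR} recorded this as the best known. Improvements
for Borsuk's problem have been announced (see the references in
\cite{ABPR}), but a partition into sets of smaller diameter does not
supply a cover by balls. We show that the base is sharp for no $b$.

\begin{theorem}\label{thm}
Fix $0<b\le1$. For all large $n$, every subset of $\R^n$ of diameter at
most one can be covered by at most $(b^{-2}+0.4985)^{n/2}$ closed balls of
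diameter $b$. In particular, $g_n\le1.2242^n$ for all large $n$.
\end{theorem}

Arman, Bondarenko, Prymak and Radchenko \cite{Gallai} deduced from
\cite{BL} that pairwise intersecting balls can be pierced by
$(\sqrt{3/2}+o(1))^n$ points. This bound improves as well.

\begin{corollary}\label{gallai}
For all large $n$, every finite family of pairwise intersecting closed
balls in $\R^n$ can be pierced by at most $1.2242^n$ points.
\end{corollary}

The mean squared distance between two subsets of a set of diameter one is
at most one. Section~\ref{centroids} derives the earlier bounds from this
fact. To go further we must find a pair of points whose squared distance
exceeds the mean by a definite amount.

Our plan resembles a step in Chalmers's proof that six parts suffice for Borsuk's
problem in $\R^4$ \cite[Proposition~2]{Chalmers}. He estimates the second
moment of \cite{ABPR} at both endpoints of a pair together. The sum is
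small because the points miss his covering balls, and large because they
are a unit apart. We also bound one moment of a pair in two ways, but its
order is proportional to $n$. The upper bound holds because no small ball
contains many endpoints. The lower bound comes from the polynomial of
Kabatiansky and Levenshtein \cite{KL}, applied to the vector joining the
endpoints. As in \cite{ABPR,Chalmers}, the circumradius decides which
estimate is used.

We shall reduce the theorem to finding one ball that contains many points
of a nonempty finite set $K$ of diameter at most one. Put $\rho=b/2$, and
let $M$ be the greatest number of points of $K$ in a closed ball of radius
$\rho$. For nonempty $A\subset K$, let $R(A)\le1$ be the circumradius,
$m(A)$ the centroid, and $v(A)$ the mean of $\norm{x-m(A)}^2$ over $A$.
The mean squared distance between $A$ and $A'$ is
\begin{equation}\label{mean}
 D(A,A')=\norm{m(A)-m(A')}^2+v(A)+v(A')\le1.
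\end{equation}
Writing $s_+=\max(s,0)$, put
\[
 \ell(A)=\frac1n\log\frac{|A|}{M},\qquad
 y(A)=\Bigl(\log\frac{R(A)}{\rho}\Bigr)_+ .
\]
Rogers \cite{Rogers} proved that for $n\ge9$ a ball of radius $s>1$ can be
covered by $Cn^{5/2}s^n$ unit balls, where $C$ is absolute. Hence
\begin{equation}\label{rogers}
 \ell(A)\le y(A)+o(1).
\end{equation}
Here and below, $o(1)$ refers to $n\to\infty$ with the numerical parameters
fixed. It is uniform in $K$ and in all choices of subsets and points.

\section{Distant centroids}\label{centroids}
If $K$ is hard to cover, it contains large subsets whose centroids are far
apart. We prove this in a form that lets us choose the subsets later.
The proof averages over centres near $K$ and bounds their volume by their
diameter, as in \cite[Theorem~1]{BVR}, but the radius varies with the centre.

\begin{proposition}\label{volume}
Let $n\ge2$ and $r>0$. Take $L\ge1$ nonempty classes of nonempty subsets of
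$K$, and call their members clusters. Suppose that all clusters $A,A'$ of
class $i$, equal or not, satisfy
\[
 v(A)\ge\sigma_i^2,\qquad D(A,A')\le D_i,
\]
where $\sigma_i\ge\rho/2$. If every $A\subset K$ with $\ell(A)\ge r$
contains a cluster, then
\[
 \frac{|K|}{M}\le\frac{600Ln^2}{\rho}\,e^{rn}Q^{n/2},\qquad
 Q=\max_i\Bigl(\frac12+\frac{D_i}{4\sigma_i^2}\Bigr).
\]
\end{proposition}

\begin{proof}
Let $f(z)$ be the least root mean square distance from $z$ to a cluster:
\[
 f(z)=\min_A\bigl(v(A)+\norm{z-m(A)}^2\bigr)^{1/2}.
\]
This function is $1$-Lipschitz. It is at least $\rho/2$ everywhere and at
most one on $K$. The open ball of radius $f(z)$ about $z$ contains no
cluster, so it contains fewer than $Me^{rn}$ points of $K$. Therefore
\begin{equation}\label{count}
 \sum_{x\in K}\int_{\norm{z-x}<f(z)}f(z)^{-n-1}\,dz
 \le Me^{rn}\int_{\R^n}f(z)^{-n-1}\,dz.
\end{equation}

Let $V$ be the volume of the unit ball. By \eqref{mean}, the centroids in
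class $i$ form a set of diameter at most $d_i=(D_i-2\sigma_i^2)^{1/2}$.
If $f(z)\le s$, then for some $i$ with $\sigma_i\le s$ the point $z$ is
within $(s^2-\sigma_i^2)^{1/2}$ of that set. By Cauchy--Schwarz, half the
diameter of this neighbourhood is at most
\[
 \frac{d_i}2+\sqrt{s^2-\sigma_i^2}
 \le s\sqrt{1+\frac{d_i^2}{4\sigma_i^2}}\le s\sqrt Q.
\]
The isodiametric inequality gives $\vol\{f\le s\}\le LVQ^{n/2}s^n$, so
\[
 \int_{\R^n}f^{-n-1}=(n+1)\int_{\rho/2}^\infty
 \frac{\vol\{f\le s\}}{s^{n+2}}\,ds\le\frac{4nLV}{\rho}\,Q^{n/2}.
\]

For the left side of \eqref{count}, fix $x\in K$ and a unit vector $u$.
Let $s_0$ be the least $s\ge0$ with $f(x+su)\le(1+1/n)s$. Since
$0<f(x+su)\le1+s$, we have $0<s_0\le n$. For $(1-1/n)s_0\le s\le s_0$,
\[
 s<f(x+su)\le(1+2/n)s_0 .
\]
The integral of $s^{n-1}f(x+su)^{-n-1}$ over this interval is at least
$e^{-5}/(ns_0)\ge e^{-5}n^{-2}$. In polar coordinates, each term of the sum
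in \eqref{count} is thus at least $e^{-5}V/n$. Finally, $4e^5<600$.
\end{proof}

Every set with $\ell(A)\ge r$ has $v(A)\ge(1-e^{-rn})\rho^2$. Taking all
these sets as one class, with $D_1=1$ and $r$ small, recovers the bounds
of \cite{BL,BR}.

\section{Two endpoints}
We now improve \eqref{mean} for sets that do not concentrate in smaller
balls. Call a finite set $S$ with $R(S)>0$ \emph{$(\theta,\omega)$-spread}
if every nonempty $T\subset S$ satisfies
\[
 \frac{|T|}{|S|}\le
 \max\Bigl\{\Bigl(\frac{R(T)}{R(S)}\Bigr)^{\theta n},\,e^{-\omega n}\Bigr\}.
\]
Concentric spheres in two orthogonal subspaces of dimension $n/2$
correspond to $\theta=1/2$, and all distances between them are equal.
A little above this value of $\theta$, some distance must exceed the mean.

\begin{proposition}\label{pair}
Fix $0<\lambda\le1/40$ and $0<c\le\min(\lambda,1/80)$, and put
\begin{equation}\label{par}
 \xi=\Bigl(1-\frac c\lambda\Bigr)_+,\qquad
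 \theta=\frac{1.003}{1+\xi^2},\qquad
 \omega=7\lambda^2+\frac1{4000}.
\end{equation}
Any two $(\theta,\omega)$-spread subsets $S_1,S_2$ of $K$, equal or not,
satisfy
\[
 D(S_1,S_2)\le1-1.996\,c\,R(S_1)R(S_2)+o(1).
\]
\end{proposition}

\subsection{The moment}
Put $\kappa=\lambda^2$ and $t=1.996\lambda$. The polynomial below is the one
used to bound spherical codes \cite{KL}. We need its size on all of
$[0,1]$, and not only at one.

\begin{lemma}\label{poly}
There are $\beta>0$ and, for each large $n$, a polynomial $\Phi\ge0$ with
the following properties. If $W$ is the scalar product of two independent,
identically distributed unit vectors in $\R^n$, then
\begin{equation}\label{lower}
 \E\bigl[\Phi(W)\mathbf 1_{W>t}\bigr]\ge\beta .
\end{equation}
Uniformly for $0\le w\le1$ and $u\ge\max(w,\sqrt{8\kappa})$,
\begin{align}
 \tfrac1n\log\Phi(w)&\le\kappa\log\frac{e(1+\kappa)u^2}{\kappa}+o(1),
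 \label{far}\\
 \tfrac1n\log\Phi(w)&\le1.0026\,\frac{w^2}2+o(1).\label{near}
\end{align}
\end{lemma}

\begin{proof}
Let $p_j$ be the orthonormal Gegenbauer polynomials for the probability
density proportional to $(1-w^2)^{(n-3)/2}$ on $[-1,1]$. We use these
standard facts \cite{DGS,KL}. The number $p_j(1)^2$ is the dimension of the
space of spherical harmonics of degree $j$, and $\E p_j(W)\ge0$. Each
product $p_ip_j$ is a nonnegative combination of $p_0=1,p_1,p_2,\ldots$.
Finally, with $p_{-1}=0$ and $a_j>0$,
\[
 wp_j=a_jp_{j+1}+a_{j-1}p_{j-1},\qquad
 a_j^2=\frac{(j+1)(j+n-2)}{(2j+n)(2j+n-2)}.
\]

Put $k=\lfloor\kappa n\rfloor$. The zeros of $p_{k+1}$ are the eigenvalues
of the symmetric tridiagonal matrix with zero diagonal and off-diagonal
entries $a_0,\ldots,a_{k-1}$. Let $\zeta$ be the largest, and let
$(f_0,\ldots,f_k)$ be a positive unit eigenvector for it. We have
$a_j=\phi(j/n)+o(1)$ uniformly, where $\phi(s)=\sqrt{s(1+s)}/(1+2s)$ is
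increasing. Row sums give $\zeta\le2\phi(\kappa)+o(1)$. Testing on the
indicator of the last $\lfloor\sqrt n\rfloor$ coordinates gives
$\zeta\ge2\phi(\kappa)-o(1)$. Since $\kappa\le1/1600$, we have
$t<2\phi(\kappa)<2\lambda$. Hence $t+\beta\le\zeta\le2\lambda$ for some
fixed $\beta>0$ and all large $n$.

Put $q=\sum_jf_jp_j$ and $\Phi=q^2$. The recurrence gives
$(w-\zeta)q=a_kf_kp_{k+1}$. Thus $\Phi$ and $(w-\zeta)\Phi$ are nonnegative
combinations of the $p_j$, and the coefficient of $p_0$ in $\Phi$ is
$\sum_jf_j^2=1$. Consequently
\[
 \E\bigl[(W-t)\Phi(W)\bigr]\ge(\zeta-t)\,\E\Phi(W)\ge\beta .
\]
Since $W-t\le\mathbf 1_{W>t}$, this proves \eqref{lower}.

In \eqref{far} we may assume $u\le1$. The zeros of $q$ are $-\zeta$, pairs
$\pm x$ with $0<x<\zeta$, and possibly zero. As $u^2\ge2\zeta^2$, each pair
satisfies $|w^2-x^2|\le u^2-x^2\le u^2(1-x^2)$. Hence
$|q(w)|\le u^{k-1}q(1)$. Now \eqref{far} follows from
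\[
 q(1)^2\le\sum_{j=0}^kp_j(1)^2\le\binom{n+k}k
 \le\Bigl(\frac{e(n+k)}k\Bigr)^k .
\]

For $w^2\ge8\kappa$, taking $u=w$ in \eqref{far} gives \eqref{near}, because
$\log(e(1+\kappa)s)\le s/2$ when $s\ge8$. For smaller $w$, consider
$\Phi(w)(1-w^2)^{\lfloor n/2\rfloor}$. This polynomial has degree
$d\le2n$. It is nonnegative on $[-1,1]$, where its integral is at most two.
By Markov's inequality for derivatives it is at least half its maximum on
an interval of length $1/(2d^2)$, so that maximum is at most $8d^2$. Thus
$\Phi(w)\le32n^2(1-w^2)^{-n/2}$. It remains to note that
$-\log(1-w^2)\le1.0026\,w^2$ when $w^2\le8\kappa\le1/200$.
\end{proof}

\subsection{Differences of endpoints}
We apply Lemma~\ref{poly} to the difference of a point of $S_1$ and a point
of $S_2$, each measured from its circumcentre. The scalar product of two
such differences has four terms. The diameter bounds two of them, which
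forces the other two to be improbably large.

\begin{proof}[Proof of Proposition~\ref{pair}]
Let $z_i$ and $R_i$ be the circumcentre and circumradius of $S_i$. Both
centres lie in $\conv K$, so $\norm{z_1-z_2}\le1$. Choose $x_i\in S_i$
uniformly and independently, and put
\[
 X=\frac{x_1-z_1}{R_1},\qquad Y=\frac{z_2-x_2}{R_2},\qquad
 \gamma(s)=\min\Bigl\{\frac{\theta s_+^2}2,\,\omega\Bigr\}.
\]
For a unit vector $u$ and $0\le s\le1$, the part of the unit ball where
$\ip xu\ge s$ lies in the ball of radius $\sqrt{1-s^2}$ about $su$.
Since $S_1$ is spread,
\begin{equation}\label{tail}
 \Prob(\ip Xu\ge s)\le e^{-n\gamma(s)}\qquad(\norm u\le1,\ s\in\R).
\end{equation}
The same holds for $Y$.

Call the pair $(X,Y)$ \emph{typical} if each of
\[
 1-\norm X,\quad 1-\norm Y,\quad |\ip X{z_1-z_2}|,\quad
 |\ip Y{z_1-z_2}|,\quad |\ip XY|
\]
is at most $n^{-1/3}$. This has probability $1-o(1)$. For the first two
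quantities use the definition of a spread set, and for the others use
\eqref{tail}. Put $\Delta=\norm{z_1-z_2}^2+R_1^2+R_2^2$. Expanding
$x_1-x_2=z_1-z_2+R_1X+R_2Y$ gives $D(S_1,S_2)=\Delta+o(1)$.

Suppose the proposition fails. Then
$\Delta\ge1-1.996cR_1R_2+\varepsilon$ for a fixed $\varepsilon>0$ and
arbitrarily large $n$. Let $(X',Y')$ be an independent copy of $(X,Y)$.
When both pairs are typical, the same expansion gives
$1\ge\norm{x_1-x_2'}^2=\Delta+2R_1R_2\ip X{Y'}+o(1)$, and likewise for
$x_1'$ and $x_2$. For large $n$ it follows that
\begin{equation}\label{cross}
 \max\{\ip X{Y'},\ip Y{X'}\}\le0.998\,c=(1-\xi)t/2 .
\end{equation}

For two typical pairs, let $W$ be the cosine of the angle between $X+Y$
and $X'+Y'$. Then $\ip{X+Y}{X'+Y'}=2W+o(1)$. Let $\mathcal E$ be the event
that both pairs are typical and $W>t$. Applying \eqref{lower} to the
direction of $X+Y$, conditioned on the pair being typical, gives
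\begin{equation}\label{big}
 \E\bigl[\Phi(W)\mathbf 1_{\mathcal E}\bigr]\ge\beta-o(1).
\end{equation}

For the opposite bound put
\[
 U_1=(1+\xi)X+(1-\xi)Y,\qquad U_2=(1-\xi)X+(1+\xi)Y.
\]
When $(X,Y)$ is typical we have $\norm{U_i}^2=2(1+\xi^2)+o(1)$, and we
define $s_1=\ip{U_1}{X'}/\norm{U_1}$ and $s_2=\ip{U_2}{Y'}/\norm{U_2}$.
Given $(X,Y)$ these are independent. By \eqref{tail}, the conditional
probability that $\gamma(s_i)\ge g$ is at most $e^{-ng}$ for
$0<g\le\omega$. Integrating in $g$ gives
\begin{equation}\label{little}
 \E\bigl[e^{n\gamma(s_1)+n\gamma(s_2)}\mathbf 1_{\mathcal E}\bigr]
 \le(1+n\omega)^2 .
\end{equation}
We claim that, for a fixed $\eta>0$, everywhere on $\mathcal E$ we have
\begin{equation}\label{claim}
 \tfrac1n\log\Phi(W)\le\gamma(s_1)+\gamma(s_2)-\eta+o(1).
\end{equation}
Together with \eqref{little} this contradicts \eqref{big}. We shall use
\begin{equation}\label{tangent}
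 \kappa\log(ea/\kappa)\le p\kappa+ae^{-p}\qquad(a>0,\ p\in\R),
\end{equation}
which is $\log s\le s-1$ at $s=ae^{-p}/\kappa$.

Suppose first that $\gamma(s_1)<\omega$ and $\gamma(s_2)<\omega$.
By \eqref{cross} and $W>t$,
\begin{align*}
 \ip{U_1}{X'}+\ip{U_2}{Y'}
 &=(1+\xi)\ip{X+Y}{X'+Y'}-2\xi\bigl(\ip X{Y'}+\ip Y{X'}\bigr)\\
 &\ge2(1+\xi)W-2\xi(1-\xi)W-o(1)=2(1+\xi^2)W-o(1).
\end{align*}
Hence $s_1+s_2\ge\sqrt{2(1+\xi^2)}\,W-o(1)$, and
\[
 \gamma(s_1)+\gamma(s_2)\ge\frac\theta4(s_1+s_2)_+^2
 \ge1.003\,\frac{W^2}2-o(1).
\]
By \eqref{near}, the claim holds in this case with $\eta=0.0002\,t^2$.

Suppose next that exactly one of the two values equals $\omega$. By symmetry
let it be $\gamma(s_1)$, and put $s=(s_2)_+$. Since $\theta>1/2$, we have
$\gamma(s_2)\ge s^2/4$. By \eqref{cross} and $\norm{U_2}\le2$,
\[
 \ip{X+Y}{X'}\le1+c,\qquad
 \ip{X+Y}{Y'}=\frac{\ip{U_2}{Y'}+2\xi\ip X{Y'}}{1+\xi}\le2s+c .
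\]
So \eqref{far} applies with $u=\frac12e^{2c+2s}+o(1)$. Using
$4\kappa s\le s^2/4+16\kappa^2$, we obtain
\[
 \tfrac1n\log\Phi(W)\le\kappa\log\frac e{4\kappa}+\kappa(17\kappa+4c)
 +\gamma(s_2)+o(1).
\]
Here $17\kappa+4c<0.07$. By \eqref{tangent} with $a=1/4$ and $p=6.93$, the
first two terms total at most $7\kappa+e^{-6.93}/4<7\kappa+0.000245$.
As $\omega=7\kappa+0.00025$, the claim holds here too.

Finally, suppose that both values equal $\omega$. Take $u=1$ in \eqref{far}
and $p=14$ in \eqref{tangent}. The left side of \eqref{claim} is then at
most $14\kappa+2e^{-14}+o(1)$, whereas $2\omega=14\kappa+0.0005$.
This proves the claim.
\end{proof}

\section{Choice of clusters}
From now on put
\[
 r=\frac7{1600}+\frac1{4000}=0.004625,\qquad c(h)=(0.0124-4h)_+ .
\]
By \eqref{rogers}, a set with $\ell(A)\ge r$ has circumradius at least
$\rho e^{r-o(1)}$. We write its circumradius approximately as
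$\rho e^{r+h}$. When $h$ is large, a suitable subset has large variance.
When $h$ is small, much of the set splits into spread pieces.

\subsection{A weight}
Each piece will maximise $\psi(\ell(S))-y(S)$ for a suitable function
$\psi$. A piece with more points admits a larger $\lambda$ in \eqref{par},
and so needs a smaller $\theta$. The slope of $\psi$ follows this
dependence.

\begin{lemma}\label{weight}
Let $0\le h<0.0031$ and $c=c(h)$. There are a continuous increasing function
$\psi$ on $\R$ with $\psi(r)>r+h$, and a finite set $\Lambda\subset[c,1/40]$,
with the following property. Whenever $\psi(a)>a$, the parameters
\eqref{par} of some $\lambda\in\Lambda$ satisfy
\[
 \omega\le a,\qquad \psi(a)-\psi(a')\le(a-a')/\theta
 \quad\text{for all }a'\le a .
\]
\end{lemma}

\begin{proof}
For $1\le j\le N$ let $\theta_j,\omega_j$ be given by \eqref{par} at
$\lambda_j=j/(40N)$. Thus $\omega_N=r$. Put $\omega_{N+1}=\infty$. Let
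$\psi$ be the continuous function that is the identity up to $\omega_1$
and has slope $\max(1,1/\theta_j)$ between $\omega_j$ and $\omega_{j+1}$.
These slopes are nondecreasing. If $\psi(a)>a$, then
$\omega_j<a\le\omega_{j+1}$ for some $j$ with $\theta_j<1$, and hence with
$\lambda_j>c$. Every slope to the left of $a$ is at most $1/\theta_j$.
So we take $\Lambda=\{\lambda_j:\lambda_j>c\}$.

Put $x=40c\in(0,1/2)$. We have
$\psi(r)-r\ge\sum_{j<N}(1/\theta_j-1)(\omega_{j+1}-\omega_j)$.
As $N\to\infty$ this sum tends to
\[
 I=\int_0^{1/40}\frac{(1-c/\lambda)_+^2-0.003}{1.003}\,14\lambda\,d\lambda
 =\frac7{1600}\cdot\frac{G(x)-0.003}{1.003},
\]
where $G(x)=1-4x+3x^2-2x^2\log x$. Since $G''(x)=-4\log x$, the function
$G$ is convex on $(0,1)$. Its tangent at $2/7$ gives
\[
 G(x)\ge\frac{45-8\log(7/2)}{49}-\frac{20-8\log(7/2)}7\,x
 >0.7138-1.426\,x .
\]
Therefore $I>0.0031-x/160=h$, and a large $N$ gives $\psi(r)>r+h$.
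\end{proof}

\subsection{Spread pieces}
We find the pieces by repeatedly removing a densest subset, as in the
spread approximations of Kupavskii and Zakharov \cite{KZ}. Their union
keeps the variance of the original set, even when each piece has smaller
circumradius.

\begin{proposition}\label{clusters}
Fix $0<\delta<1/4$. For large $n$ there is a family of clusters such that
every $A\subset K$ with $\ell(A)\ge r$ contains one of them. The number of
classes is bounded in terms of $b$ and $\delta$. For each class there is
$h\ge0$ such that its members $A,A'$ satisfy
\[
 v(A)\ge\rho^2e^{2(r+h-2\delta)},\qquad
 D(A,A')\le1-1.996\,c(h)\rho^2+o(1).
\]
\end{proposition}

\begin{proof}
We construct one cluster inside each $A_0\subset K$ with $\ell(A_0)\ge r$.
Choose a nonempty $F\subset A_0$ maximising $\log|F|-\sqrt n\,R(F)^2$.
Comparison with $A_0$ gives $\ell(F)\ge r-n^{-1/2}$, so $y(F)\ge r-o(1)$
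by \eqref{rogers}. Let $h$ be the least nonnegative multiple of $\delta$
with $y(F)\le r+h$. There are boundedly many possible values of $h$, and
$R(F)\ge\rho e^{r+h-\delta}$ for large $n$.

By maximality, a ball of squared radius $R(F)^2-s$ contains at most
$e^{-s\sqrt n}|F|$ points of $F$. Suppose $A\subset F$ and
$|A|\ge\alpha|F|$, where $\alpha>0$ is fixed. Centring these balls at
$m(A)$ and integrating over $s>0$ gives, for large $n$,
\begin{equation}\label{variance}
 v(A)\ge R(F)^2-\frac1{\alpha\sqrt n}\ge\rho^2e^{2(r+h-2\delta)} .
\end{equation}
If $h\ge0.0031$, take $F$ itself as a cluster, in a class labelled by $h$.
Here $c(h)=0$, so \eqref{mean} gives the bound on $D$.

Otherwise take $\psi$ and $\Lambda$ from Lemma~\ref{weight}, depending only
on $h$. Let $F'\subset F$ have at least $|F|/2$ points, and choose a
nonempty $S\subset F'$ maximising $\psi(\ell(S))-y(S)$. By \eqref{rogers}
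and comparison with $F'$,
\[
 \psi(\ell(S))-\ell(S)\ge\psi(\ell(F'))-y(F')-o(1)
 \ge\psi(r)-r-h-o(1).
\]
This is positive for large $n$. Let $\lambda,\theta,\omega$ be given by
Lemma~\ref{weight} at $a=\ell(S)$. Then $\ell(S)\ge\omega>0$, so $|S|>M$
and $R(S)>\rho$.

We check that $S$ is $(\theta,\omega)$-spread. Let $T\subset S$ be nonempty.
If $R(T)\le\rho$, then $|T|\le M\le e^{-\omega n}|S|$. If $R(T)>\rho$,
maximality gives
\[
 \log\frac{R(S)}{R(T)}=y(S)-y(T)\le\psi(\ell(S))-\psi(\ell(T))
 \le\frac1{\theta n}\log\frac{|S|}{|T|},
\]
as required.

Starting from $F'=F$, remove such pieces until fewer than $|F|/2$ points
remain. For some $\lambda\in\Lambda$, the union $A$ of the pieces with
parameter $\lambda$ has at least $|F|/(2|\Lambda|)$ points. Take $A$ as a
cluster, in a class labelled by $(h,\lambda)$. It satisfies
\eqref{variance}. For two clusters of this class, $D(A,A')$ is a weighted
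average of the numbers $D(S,S')$ over their pieces. Since $c(h)<1/80$,
Proposition~\ref{pair} bounds each of these by $1-1.996\,c(h)\rho^2+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
We first show that
\begin{equation}\label{oneball}
 (|K|/M)^{2/n}\le b^{-2}+0.49849+o(1).
\end{equation}
This is clear if $\ell(K)<r$. Otherwise Propositions~\ref{volume}
and~\ref{clusters} bound the left side by
\[
 \tfrac12e^{2r}+e^{4\delta}\sup_{h\ge0}
 \bigl(b^{-2}-0.499\,c(h)\bigr)e^{-2h}+o(1).
\]
Since $b\le1$ and $c(h)+4h\ge0.0124$,
\[
 \bigl(b^{-2}-0.499\,c(h)\bigr)e^{-2h}
 \le b^{-2}-1+e^{-0.499(c(h)+4h)}\le b^{-2}-1+e^{-0.0061876}.
\]
We have $e^{-0.0061876}<0.99384$ and $\frac12e^{2r}<0.50465$. As $\delta$ is
arbitrary, \eqref{oneball} follows.

Now take any nonempty set of diameter at most one. Fix $0<b_1<b$ with
$b_1^{-2}+0.49849<b^{-2}+0.4985$, and put $\varepsilon=(b-b_1)/2$.
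A maximal $\varepsilon$-separated subset $K_0$ has at most
$(1+2/\varepsilon)^n$ points. By \eqref{oneball} for $b_1$, every nonempty
subset of $K_0$ has a proportion at least
$p=(b_1^{-2}+0.49849+o(1))^{-n/2}$ of its points in one ball of diameter
$b_1$. Choosing such balls greedily covers $K_0$ in at most
$1+p^{-1}\log|K_0|$ steps. For large $n$ this is less than
$(b^{-2}+0.4985)^{n/2}$. Increasing each radius by $\varepsilon$ covers the
whole set. The last assertion holds because $1.4985<1.2242^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{gallai}]
We sort the balls by radius, following \cite{Gallai}. Scale and translate so
that a smallest member is the unit ball about zero. A member of radius at
least five contains a ball of radius five that meets the unit ball. The
centre of that ball has norm at most six. By Rogers's theorem, some set of
$Cn^{5/2}(6/5)^n$ points comes within distance five of every such centre.
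It therefore pierces all these members.

Put $q=\sqrt{1.0001}$, and divide the other members into boundedly many
groups with radii in intervals $[s,qs]$. The centres in one group form a
set of diameter at most $2qs$. Theorem~\ref{thm} with $b=1/q$ covers them
by at most $1.4986^{n/2}$ balls of radius $s$, whose centres pierce the
group. Since $(6/5)^2<1.4986<1.2242^2$, the total is at most $1.2242^n$ for
large $n$.
\end{proof}

\section{Concluding remarks}
Theorem~\ref{thm} rules out $\sqrt{3/2}$ as the growth rate of $g_n$, but
the gain is small and we have not determined the true rate. For large $n$
we now have $1.1602<g_n^{1/n}<1.2242$.

\smallskip\noindent\emph{Does $g_n^{1/n}$ converge, and is its limit already
attained by sets invariant under permutations of the coordinates?}

\smallskip
The rate for finite invariant sets is given by a rate-distortion formula in
\cite[Theorem~2]{Sym}, and the computations there suggest a value close to
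$1.1605$. A positive answer would therefore be expected to close the gap
near its lower end.

\section*{AI Declaration}
The proofs and the text were produced by Claude, an AI system made by
Anthropic. The proofs use no computer calculation and have not been formalised.

\begin{thebibliography}{99}
\bibitem{ABP}
A.~Arman, A.~Bondarenko and A.~Prymak, \emph{Convex bodies of constant width
with exponential illumination number}, Discrete Comput. Geom. \textbf{74}
(2025), 196--202.
\bibitem{Gallai}
A.~Arman, A.~Bondarenko, A.~Prymak and D.~Radchenko, \emph{On a Gallai-type
problem and illumination of spiky balls and cap bodies},
\href{https://arxiv.org/abs/2408.01341}{arXiv:2408.01341} (2024).
\bibitem{Sym}
A.~Arman, A.~Bondarenko, A.~Prymak and D.~Radchenko, \emph{On Gr\"unbaum's
problem for symmetric configurations},
\href{https://arxiv.org/abs/2607.22032}{arXiv:2607.22032} (2026).
\bibitem{ABPR}
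A.~Arman, A.~Bondarenko, A.~Prymak and D.~Radchenko, \emph{Borsuk number in
four dimensions is at most seven},
\href{https://arxiv.org/abs/2610.39078}{arXiv:2610.39078} (2026).
\bibitem{BR}
A.~I.~Bikeev and A.~M.~Raigorodskii, \emph{On upper bounds for the number of
parts in the problem of partitioning sets into parts of smaller diameter},
Math. Notes \textbf{119} (2026), 406--415.
\bibitem{BVR}
A.~I.~Bikeev, V.~A.~Voronov and A.~M.~Raigorodskii, \emph{Upper bounds for
covering sets in $\ell_p^n$ by $\ell_p$-balls of prescribed diameter},
\href{https://arxiv.org/abs/2611.35729}{arXiv:2611.35729} (2026).
\bibitem{BL}
J.~Bourgain and J.~Lindenstrauss, \emph{On covering a set in $\R^N$ by balls
of the same diameter}, Geometric Aspects of Functional Analysis (1989--90),
Lecture Notes in Math. \textbf{1469}, Springer, 1991, 138--144.
\bibitem{Chalmers}
L.~R.~Chalmers, \emph{The four-dimensional Borsuk number is five or six},
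\href{https://arxiv.org/abs/2611.17375}{arXiv:2611.17375} (2026).
\bibitem{Danzer}
L.~Danzer, \emph{On the $k$-th diameter in $E^d$ and a problem of
Gr\"unbaum}, Proc. Colloquium on Convexity (Copenhagen, 1965), 41.
\bibitem{DGS}
P.~Delsarte, J.~M.~Goethals and J.~J.~Seidel, \emph{Spherical codes and
designs}, Geom. Dedicata \textbf{6} (1977), 363--388.
\bibitem{Grunbaum}
B.~Gr\"unbaum, \emph{Borsuk's problem and related questions}, Proc. Sympos.
Pure Math. \textbf{7}, Amer. Math. Soc., 1963, 271--284.
\bibitem{KL}
G.~A.~Kabatiansky and V.~I.~Levenshtein, \emph{Bounds for packings on a
sphere and in space}, Problems Inform. Transmission \textbf{14} (1978), 1--17.
\bibitem{KZ}
A.~Kupavskii and D.~Zakharov, \emph{Spread approximations for forbidden
intersections problems}, Adv. Math. \textbf{445} (2024), 109653.
\bibitem{Rogers}
C.~A.~Rogers, \emph{Covering a sphere with spheres}, Mathematika \textbf{10}
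(1963), 157--164.
\end{thebibliography}
\end{document}
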